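\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}

\title{On knots whose ribbon genus exceeds their slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a knot in $S^3$ which bounds a smooth surface of genus four in the standard $4$-ball, but no ribbon surface of genus four. Thus the higher genus version of the slice-ribbon conjecture is false. The surface comes from a link in $S^1\times S^2$, and the obstruction is an equation with no solution in a finite solvable group. We then show that the gap between the two genera can be arbitrarily large. Finally, by local knotting, we obtain the same phenomenon for cobordisms in $Y\times[0,1]$, for every closed oriented $3$-manifold $Y$.
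\end{abstract}
\maketitle

\section*{Introduction}

A smooth cobordism between two knots in a $3$-manifold $Y$ is a surface in $Y\times[0,1]$. It is called \emph{ribbon} if it has no local maxima. In that case it can be described inside $Y$, by adding unknots and attaching bands. A basic question is whether local maxima are ever needed to minimize the genus.

For disks and $Y=S^3$ this is Fox's slice-ribbon problem \cite{Fox}. For general surfaces it asks whether the ribbon genus $g_r$ of a knot is always equal to its smooth slice genus $g_*$; see \cite{Rud}, and \cite{Eis} for links. Equality holds for quasipositive knots \cite{Rud2}. The disk case holds for two-bridge knots \cite{Lis}, and there are well known potential counterexamples \cite{GST}. As far as we know, no knot with $g_r>g_*$ has been found before.

In \cite{Cel}, Celoria studies how knots in $S^3$ act by connected sum on knots in an arbitrary $3$-manifold, and compares several notions of cobordism genus in $Y\times[0,1]$. We show that the ribbon version of this genus differs from the smooth one in every $3$-manifold. The main case is $S^3$ itself.

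\begin{thm}\label{thm:one}
There is a knot $K_1\subset S^3$ with $g_*(K_1)=4$ and $g_r(K_1)\ge5$.
\end{thm}

The gap can be made as large as we like. The lower bound also applies to the homotopy-ribbon genus $g_{hr}\le g_r$ (Definition \ref{def:genera}).

\begin{thm}\label{thm:many}
For every $N\ge1$ there is a knot $K_N\subset S^3$ such that
$$g_{TOP}(K_N)=g_*(K_N)=4N,\qquad g_r(K_N)\ge g_{hr}(K_N)>(4+10^{-8})N.$$
\end{thm}

Letting these knots act by connected sum gives the following.

\begin{thm}\label{thm:Y}
Let $K$ be a knot in a closed oriented $3$-manifold $Y$, with $[K]=0$ in $H_1(Y;\Z/2)$. There is a constant $C=C(Y,K)$ with the following property. For every $N$, the knots $K$ and $K\#K_N$ cobound a smooth surface of genus $4N$ in $Y\times[0,1]$, but every ribbon cobordism from $K$ to $K\#K_N$ has genus at least $(4+10^{-8})N-C$.
\end{thm}

The knot $K_1$ contains a tangle $T$ and its mirror image. We cancel them against each other across a $1$-handle, which leaves a link in $S^1\times S^2$. We then cancel the $1$-handle with a $2$-handle that runs over it three times. In the group of the resulting surface, the generator $s$ of the $1$-handle conjugates one tangle to the other, and satisfies an equation
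\begin{equation}\label{eq:intro}
g_1s^{-1}g_2\,s\,g_3\,s=1
\end{equation}
whose coefficients come from the knot group. For a suitable $T$, Casson--Gordon signatures force a ribbon surface of the same genus to provide a solution of \eqref{eq:intro} in a prescribed finite quotient of the knot group. We choose that quotient so that there is no solution.

Several ingredients are classical. Cancelling a tangle against its mirror image underlies the symmetric unions of \cite{KT}; see also the annulus modifications of \cite{CD}. Slice disks built from cancelling handles appear in \cite{Sum}, and equations over groups were used in link concordance by J.~Levine \cite{Lev}. That ribbon disks obey stronger signature constraints than slice disks goes back to Casson and Gordon \cite{CG78,CG86}; see also \cite{Fri}. Forcing the values of characters by tying in knots with large signatures is the technique of Gilmer \cite{Gil83} and Litherland \cite{Lit}.

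We do not settle the slice-ribbon conjecture for disks: our construction uses positive genus in an essential way. The last section records two further consequences, one being that $g_r$ is not a concordance invariant.

\section{Definitions}\label{sec:defi}

Manifolds and surfaces are compact and oriented. We write $e(\cdot)$ for the Euler characteristic and $\F_p$ for the field with $p$ elements.

\begin{defi}\label{def:genera}
Let $F\subset\D^4$ be a connected locally flat surface bounded by a knot $K$. It is \emph{ribbon} if it is smooth and the radial function restricts to a Morse function without interior local maxima. It is \emph{homotopy-ribbon} \cite{CG83} if $\pi_1(S^3\setminus K)\to\pi_1(\D^4\setminus F)$ is onto. The least genus of a locally flat, smooth, ribbon or homotopy-ribbon surface for $K$ is denoted by $g_{TOP}(K)$, $g_*(K)$, $g_r(K)$ or $g_{hr}(K)$ respectively.
\end{defi}

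The exterior of a ribbon surface is built from the knot exterior with handles of index at least $2$. Hence ribbon surfaces are homotopy-ribbon, and
$$g_{TOP}\le g_*\le g_r,\qquad g_{TOP}\le g_{hr}\le g_r.$$
A \emph{ribbon cobordism} from $K\subset Y\times\{0\}$ to $K'\subset Y\times\{1\}$ is a smooth connected cobordism on which the height function is Morse, without interior local maxima. For the same reason as above, $\pi_1(Y\setminus K')$ surjects onto the fundamental group of its complement.

Let $\gamma$ be a framed circle in a $3$-manifold $Z$, and $J$ a knot in $S^3$. To \emph{infect} $Z$ along $\gamma$ by $J$, replace a tubular neighborhood of $\gamma$ with the exterior of $J$, matching the meridian and longitude of $J$ with the longitude and meridian of $\gamma$. The result $Z'$ has a degree one map to $Z$. This map is onto on $\pi_1$ and an isomorphism on homology, and we use it to identify $H_*(Z')$ with $H_*(Z)$. Infecting a ball along a $0$-framed unlink gives a ball again. In this way we can infect a tangle or a link along an unlink in its complement.

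For a closed $3$-manifold $Z$, a prime $p$ and $\chi\in H^1(Z;\F_p)$, let $\sigma(Z,\chi)$ be the Casson--Gordon signature \cite{CG78}. If $\chi$ extends over a topological $4$-manifold $X$ with $\partial X=Z$, then $\sigma(Z,\chi)$ is the difference between the twisted and the ordinary signature of $X$. Put $\zeta_p=\exp(2\pi i/p)$. Reducing the twisted chain complex of $X$ over $\Z[\zeta_p]$ modulo $1-\zeta_p$ shows that the twisted Betti numbers of $X$ are at most its Betti numbers over $\F_p$. Therefore
\begin{equation}\label{eq:bound}
|\sigma(Z,\chi)|\le2\dim H_2(X;\F_p).
\end{equation}

We use three known results, in which $\sigma_J$ denotes the Tristram--Levine signature function of $J$.

\begin{enumerate}
\item[(A)] (\cite{Lit}; see \cite[Sec.~4]{Cha} for general $Z$.) If $Z'$ is obtained by infecting $Z$ along disjoint circles $\gamma_i$ by knots $J_i$, then
$$\sigma(Z',\chi)=\sigma(Z,\chi)+\sum_i\sigma_{J_i}\big(\zeta_p^{\chi(\gamma_i)}\big).$$
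\item[(B)] (\cite{CL}.) For distinct unit complex numbers $\omega_1,\dots,\omega_r$ with positive imaginary part, the homomorphisms $J\mapsto\sigma_J(\omega_i)$ are linearly independent. So the vectors $(\sigma_J(\omega_i))_i$ form a subgroup of finite index in $\Z^r$.
\item[(C)] (\cite{Gil82,FG}.) Let $K$ bound a locally flat surface of genus $g$, let $Z$ be its double branched cover, and let $b=\dim H^1(Z;\F_p)$. Then $H^1(Z;\F_p)$ has a subspace of dimension at least $b/2-g$ on which $|\sigma(Z,\chi)|\le b+6g+1$.
\end{enumerate}

Statement (C) is a weak form of Gilmer's genus bound. We need it only for the inequality $g_{TOP}(K_N)\ge4N$, and not to separate $g_r$ from $g_*$.

\section{Ribbon surfaces and the fundamental group}\label{sec:fund}

\begin{defi}
A \emph{surjective filling} of a closed connected $3$-manifold $Z$ is a connected topological $4$-manifold $X$ such that $\partial X=Z$ and $\pi_1(Z)\to\pi_1(X)$ is onto.
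\end{defi}

A connected finite cover of a surjective filling is again a surjective filling of its boundary. If $F$ is a homotopy-ribbon surface of genus $g$ for $K$, then the double cover of $\D^4$ branched along $F$ is a surjective filling of the double branched cover of $K$. Its Euler characteristic is $1+2g$.

\begin{lemma}\label{lem:count}
Let $X$ be a surjective filling of $Z$, let $b=\dim H^1(Z;\F_p)$, and let $P$ be the image of $H^1(X;\F_p)$ in $H^1(Z;\F_p)$. Then
$$2\dim P\ge b+1-e(X),$$
and $|\sigma(Z,\chi)|\le2(e(X)+b-1)$ for every $\chi\in P$.
\end{lemma}

\begin{proof}
Work over $\F_p$, and let $b_i$ be the Betti numbers of $X$. Since $H_1(X,Z)=0$, we have $b_3=0$ and $\dim P=b_1\le b$. Hence $b_2=e(X)-1+b_1$. The exact sequence
$$H^1(X)\to H^1(Z)\to H^2(X,Z)\cong H_2(X)$$
gives $b\le b_1+b_2$, which is the first inequality. The second follows from \eqref{eq:bound}.
\end{proof}

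We will apply this lemma along a tower of four finite groups. Put
$$p_0=3,\qquad p_1=13,\qquad p_2=2^{13}-1=8191.$$
These are primes, and $2$ has multiplicative order $13$ modulo $p_2$. Let $\theta=(12)\in\mathfrak S_3$ and $\Gamma_0=\langle\theta\rangle$. Define $\Gamma_{j+1}=V_j\rtimes\Gamma_j$, where $V_j$ is the following $\F_{p_j}$-vector space.
\begin{itemize}
\item $V_0=\F_3$, with $\theta$ acting by $-1$. Thus $\Gamma_1=\mathfrak S_3$.
\item $V_1=\{v\in\F_{13}^3: v_1+v_2+v_3=0\}$, with $\mathfrak S_3$ permuting the coordinates.
\item $V_2=\F_{8191}^3$, with $\mathfrak S_3$ permuting the coordinates and $v\in V_1$ acting by $\operatorname{diag}(2^{v_1},2^{v_2},2^{v_3})$.
\end{itemize}
Each $\Gamma_j$ is both a subgroup and a quotient of $\Gamma_3$. Write $\Gamma_j=G_j\rtimes\langle\theta\rangle$, with $G_j$ of odd order. The groups $G_0,G_1,G_2$ have orders $1,3,507$. Fix a prime $p_3\ge2|G_3|$. Then
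\begin{equation}\label{eq:large}
2|G_j|\le p_j\qquad\text{for }j=0,1,2,3.
\end{equation}

The normal closure of $\theta$ in $\Gamma_3$ contains $\mathfrak S_3$, hence $[V_1,\mathfrak S_3]=V_1$, hence $[V_2,V_1]=V_2$. So we can fix conjugates $\theta_1,\dots,\theta_m$ of $\theta$ that generate $\Gamma_3$. The two elements
$$a=(1,1,-2)\in V_1,\qquad b=(1,1,0)\in V_2$$
commute with $\theta$. From now on $a$ and $b$ denote these elements.

\begin{lemma}\label{lem:nosol}
No $s\in G_3$ satisfies $a\,s^{-1}a^{-1}s\,b\,s=1$.
\end{lemma}

\begin{proof}
Let $s$ be a solution. In $G_1$ both $a$ and $b$ are trivial, so the image of $s$ is trivial. In $G_2$ the image of $s$ therefore lies in $V_1$ and commutes with $a$, while $b$ is trivial. So this image is trivial too, and $s\in V_2$. In additive notation the equation now reads $(2-a)s+b=0$. Since $a$ acts by $\operatorname{diag}(2,2,\frac14)$, the first coordinate of the left side is $1$, a contradiction.
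\end{proof}

\section{The examples}\label{sec:ex}

Fix $N\ge1$. The construction has $N$ blocks, indexed by a superscript $\mu$ which we omit when dealing with a single block. For Theorem \ref{thm:one} it is enough to take $N=1$.

\subsection*{An unlink}
Let $U\subset S^3$ be an unlink with $1+N(m+1)$ components, bounding a fixed system of disjoint disks. Call its standard meridians $t$ and $y_1^\mu,\dots,y_m^\mu,z^\mu$. Choose words $\hat a,\hat b$ in $y_1,\dots,y_m$ which evaluate to $a,b$ under $y_i\mapsto\theta_i$. They have even length. In each block set
$$g_1=\hat a,\qquad g_2=\hat a^{-1},\qquad g_3=z\,t\,\hat b.$$

Choose $2N$ disjoint balls $B^\mu_\pm$, and paths from the base point to them, all missing the disks bounded by $U$. Choose orientation reversing diffeomorphisms $\varrho\colon B_+\to B_-$. Remove the interiors of the balls and glue each $\partial B_+$ to $\partial B_-$ by $\varrho$. The result is $\#^N S^1\times S^2$.

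In each summand, isotope the core circle to a curve $c$ which meets the gluing sphere three times, with signs $+,-,+$. Suitably oriented, $c$ is cut into three consecutive arcs:
\begin{itemize}
\item $c_1$, from $\partial B_+$ to $\partial B_+$;
\item $c_2$, from $\partial B_-$ to $\partial B_-$;
\item $c_3$, from $\partial B_+$ to $\partial B_-$.
\end{itemize}
Closed up through the balls and the base paths, each arc gives an element of $\pi_1(S^3\setminus U)$. By an isotopy of the arcs relative to their endpoints, during which they may cross $U$, we arrange that $c_i$ represents $g_i$. Ignoring $U$, the link $c^1\cup\dots\cup c^N$ is still isotopic to the link of core circles.

Take a thin framed neighborhood $c\times\D^2$, and two disjoint arcs $I,I'$ in the interior of $\D^2$. The six strips $c_i\times I$ and $c_i\times I'$ meet $\partial B_+$ in six arcs. Attach to these arcs six disjoint standard half-disks in $B_+$, and attach their images under $\varrho$ in $B_-$. This extends the strips to disjoint disks $\Delta_i,\Delta_i'$ in $S^3\setminus U$. We orient them using orientations of the annuli $c\times I$ and $c\times I'$.

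Let $L_0$ be the union of $U$ and the boundaries of all these disks. It has $k+1$ components, where $k=N(m+7)$.

Each half-disk determines a meridian of $L_0$, up to inversion: follow the base path to its ball, pierce that half-disk once while missing the others, and return. Let $x_i,x_i'$ be the meridians at the initial ends of $\Delta_i,\Delta_i'$. Those at the terminal ends are $g_i^{-1}x_ig_i$ and $g_i^{-1}x_i'g_i$. Shrinking each disk to its initial half-disk shows that $L_0$ is an unlink, with standard meridians $t,y_i^\mu,z^\mu,x_i^\mu,x_i'^\mu$.

Let $\W$ be the quotient of $\pi_1(S^3\setminus L_0)$ by the squares of the meridians. It is a free product of $k+1$ copies of $\Z/2$. Its subgroup $\Phi$ of even words is free on the $k$ elements $\ell t$, where $\ell\ne t$ is a standard meridian. In $\W$, the meridians of the half-disks in $B_+$, and their images under $\varrho$, are
\begin{equation}\label{eq:ab}
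\begin{aligned}
\alpha_1&=x_1,&\alpha_2&=g_1^{-1}x_1g_1,&\alpha_3&=x_3,\\
\beta_1&=g_3^{-1}x_3g_3,\quad&\beta_2&=x_2,&\quad\beta_3&=g_2^{-1}x_2g_2,
\end{aligned}
\end{equation}
together with $\alpha_4,\alpha_5,\alpha_6$ and $\beta_4,\beta_5,\beta_6$, given by the same formulas with $x_i'$ in place of $x_i$.

\subsection*{The knot and its surface}
Let $n=p_0p_1p_2p_3$. The standard ribbon disk of $T_{2,n}\#-T_{2,n}$ has two minima and one band, and these give the two-bridge presentation of the group of $T_{2,n}$. Join the component of $L_0$ with meridian $t$ to each of the others by such a band, compatibly with the orientations. We obtain the knot
$$R=\#^k\,(T_{2,n}\#-T_{2,n}).$$
Its double branched cover $\Sigma_R$ is a connected sum of $2k$ lens spaces of order $n$.

Let $\kappa_1,\dots,\kappa_k$ be small circles around the bands. Killing them in $\pi_1(S^3\setminus R)$ gives the group of the ribbon disk. Killing also the squares of the meridians gives $\W/\langle\!\langle(\ell t)^n\rangle\!\rangle$. Hence
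\begin{equation}\label{eq:quot}
\pi_1(\Sigma_R)/\langle\!\langle\text{lifts of the }\kappa_i\rangle\!\rangle=\Phi/\langle\!\langle(\ell t)^n:\ell\neq t\rangle\!\rangle .
\end{equation}

In each block, and for each $v=(v_2,\dots,v_6)\in\{0,\dots,p_3-1\}^5$, choose a circle $\eta_v\subset B_+\setminus L_0$ representing the word
$$(\alpha_2\alpha_1)^{v_2}\cdots(\alpha_6\alpha_1)^{v_6}$$
in the meridians of the six half-disks. After crossing changes among these circles, we may assume that they form an unlink in $B_+$. Put $\bar\eta_v=\varrho(\eta_v)$. By general position the bands miss all these circles, and the $\eta_v^\mu$, $\bar\eta_v^\mu$ and $\kappa_i$ together form an unlink in $S^3$.

\begin{defi}
The knot $K_N$ is obtained from $R$ by infecting along each $\kappa_i$ by a knot $J_i$, along each $\eta^\mu_v$ by a knot $J^\mu_v$, and along each $\bar\eta^\mu_v$ by the mirror image of $J^\mu_v$, using the gluing mirrored by $\varrho$.
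\end{defi}

The infecting knots will be chosen below. The upper bound on the slice genus does not depend on them.

\begin{prop}\label{prop:surface}
The knot $K_N$ bounds a smooth surface of genus $4N$ in the standard $\D^4$.
\end{prop}

\begin{proof}
Let $L$ be the link obtained from $L_0$ by the same infections. Those along the $\kappa_i$ do not change the link. So $L$ agrees with $L_0$ outside the balls, and it meets $B_+$ and $B_-$ in a tangle $T$ with six arcs and in its mirror image $\varrho(T)$. The knot $K_N$ is obtained from $L$ by attaching $k$ oriented bands.

Start with $L\times[0,1]\subset S^3\times[0,1]$. In each block, attach a $1$-handle $B_+\times[0,1]$ along $B_+$ and $B_-$ using $\varrho$, and add the six bands $T\times[0,1]$ to the surface. The upper boundary is now $\#^NS^1\times S^2$. The surface meets it in $U$ and in the oriented boundaries of the annuli $c\times I$ and $c\times I'$.

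Next, attach a $2$-handle along each framed curve $c$. In each block, cap off the four circles $c\times(\partial I\cup\partial I')$ with parallel copies of the core. The handles cancel, so the $4$-manifold $X_1$ built so far is diffeomorphic to $S^3\times[0,1]$. Only $U$ remains in its upper boundary.

Let $X_2$ be obtained from $\natural^NS^1\times\D^3$ by attaching $2$-handles along the same framed curves. These handles cancel too, so $X_2\cong\D^4$, and $\partial X_2$ is the upper boundary of $X_1$. Pushing the spanning disks of $U$ into $\natural^NS^1\times\D^3$ gives disjoint smooth disks for $U$ in $X_2$.

Thus $L$ bounds a smooth oriented surface without closed components in $X_1\cup-X_2\cong\D^4$. As $U$ has $k+1-6N$ components, its Euler characteristic is
$$-6N+4N+(k+1-6N)=k+1-8N.$$
Adding the $k$ bands gives a connected surface for $K_N$ with Euler characteristic $1-8N$.
\end{proof}

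\subsection*{Covers}
Let $\Sigma$ be the double branched cover of $K_N$. A \emph{labelling} is a function $\lambda\colon\{1,\dots,N\}\to\{0,1,2,3\}$. Given a labelling, put
$$j=\max\lambda,\qquad G=G_j,\qquad p=p_j,\qquad\Lambda=\F_p[G].$$
Define $\psi_\lambda\colon\W\to\Gamma_j$ by sending $y_i^\mu$ to the projection of $\theta_i$ to $\Gamma_{\lambda(\mu)}\subset\Gamma_j$, and every other standard meridian to $\theta$. This homomorphism is onto, and it maps $\Phi$ onto $G$. In each block the elements $h_i=\psi_\lambda(g_i)$ are the projections of $a,a^{-1},b$ to $\Gamma_{\lambda(\mu)}$. They commute with $\theta$, so
\begin{equation}\label{eq:theta}
\psi_\lambda(\alpha_i)=\psi_\lambda(\beta_i)=\theta\qquad\text{for every labelling and every block.}
\end{equation}

The exponent of $G$ divides $n/p$. By \eqref{eq:quot}, $\psi_\lambda$ induces surjections $\pi_1(\Sigma)\to\pi_1(\Sigma_R)\to G$. Denote the corresponding covers by $\Sigma^\lambda$ and $\Sigma_R^\lambda$. Each infection circle has trivial image in $\Gamma_j$, so it has $2|G|$ homeomorphic lifts to $\Sigma_R^\lambda$. The manifold $\Sigma^\lambda$ is obtained by infecting $\Sigma_R^\lambda$ along all these lifts.

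The group $\pi_1(\Sigma_R)$ is the quotient of a free group of rank $2k$ by the $n$-th powers of its generators. These relators are $p$-th powers of elements in the kernel of the map to $G$, so they do not affect the mod $p$ first homology of that kernel. By Schreier's formula,
\begin{equation}\label{eq:b1}
\dim H_1(\Sigma^\lambda;\F_p)=|G|(2k-1)+1.
\end{equation}
By \eqref{eq:quot} and the same argument, the quotient of $H_1(\Sigma^\lambda;\F_p)$ by the lifts of the $\kappa_i$ is the $\Lambda$-module
\begin{equation}\label{eq:M}
\M=H_1(\ker\psi_\lambda;\F_p),\qquad\dim\M=|G|(k-1)+1.
\end{equation}

For an involution $w\in\W$ with $\psi_\lambda(w)=\theta$, let $[w]\in\M$ be the class of $wt$. Conjugation by $t$ sends $[w]$ to $-[w]$. If $w'$ is another such involution, then $ww'$ has class $[w]-[w']$. If $g\in\Phi$ and $\psi_\lambda(g)$ commutes with $\theta$, then the identity $g^{-1}wgt=(g^{-1}wtg)(g^{-1}tgt)$ gives
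\begin{equation}\label{eq:conj}
[g^{-1}wg]=\psi_\lambda(g)^{-1}[w]+[g^{-1}tg].
\end{equation}
In each block define linear maps $\alpha,\beta\colon\F_p^5\to\M$ by
$$\alpha(v)=\sum_{i=2}^6v_i([\alpha_i]-[\alpha_1]),\qquad\beta(v)=\sum_{i=2}^6v_i([\beta_i]-[\beta_1]).$$
The lifts of $\eta_v$ have classes $\pm s\,\alpha(v)$ in $\M$, with $s\in G$, and those of $\bar\eta_v$ have classes $\pm s\,\beta(v)$.

\subsection*{The infecting knots}
Let $C_0$ be the maximum of $|\sigma(\Sigma_R^\lambda,\chi)|$ over the finitely many pairs of a labelling $\lambda$ and a class $\chi\in H^1(\Sigma_R^\lambda;\F_p)$. Let
$$C_1=4|G_3|(k+5N).$$
Neither constant depends on the infecting knots.

Consider the numbers $\sigma_J(\zeta_q^r)$, where $J$ runs through the $J_i$ and $J_v^\mu$, the prime $q$ runs through $p_0,\dots,p_3$, and $0<r<q/2$. By (B) we can choose the knots so that, in some order, these numbers form a sequence that grows as fast as we wish. We choose them so that the following holds.
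\begin{itemize}
\item[$(*)$] An integer combination of these numbers, with coefficients not all zero and of absolute value at most $2|G_3|$, has absolute value greater than $C_0+C_1$.
\end{itemize}
This completes the definition of $K_N$.

\begin{prop}\label{prop:key}
Fix a labelling $\lambda$. Let $P\subset H^1(\Sigma^\lambda;\F_p)$ be a $G$-invariant subspace on which $|\sigma(\Sigma^\lambda,\chi)|\le C_1$. Then every $\chi\in P$ factors through $\M$. The annihilator $\A\subset\M$ of $P$ contains a submodule $\B$ such that:
\begin{enumerate}
\item $\B$ lies in the submodule generated by the $[\alpha_i^\mu]$ and $[\beta_i^\mu]$;
\item $\dim\B\ge|G|\big(4N+\frac12|\lambda^{-1}(3)|\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: signatures.} Let $\chi\in P$. By (A), the difference $\sigma(\Sigma^\lambda,\chi)-\sigma(\Sigma_R^\lambda,\chi)$ is an integer combination of the numbers $\sigma_J(\zeta_p^r)$. For $J=J_i$, the coefficient counts the lifts of $\kappa_i$ on which $\chi=\pm r$. For $J=J_v$, it is the number of such lifts of $\eta_v$ minus the number of such lifts of $\bar\eta_v$. By $(*)$ all the coefficients vanish.

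So $\chi$ vanishes on all lifts of the $\kappa_i$, and factors through $\M$. Since $\eta_v$ and $\bar\eta_v$ have equally many lifts, $\chi$ takes the same values up to sign on the two sets of lifts. Hence, in each block, for every $v\in\F_p^5$ and $\chi\in P$ there is $u\in\pm G\subset\Lambda$ with
$$\chi\big(\beta(v)-u\,\alpha(v)\big)=0.$$

\emph{Step 2: one $u$ for each block.} A finite vector space over $\F_p$ is not a union of $p$ or fewer proper subspaces. By \eqref{eq:large} there are at most $p$ choices for $u$. Applying this to $P$, with $v$ fixed, gives $u$ with $\beta(v)-u\,\alpha(v)\in\A$. Applying it again to $\F_p^5$ gives a single $u=u^\mu$ which works for all $v$.

Put $r_i=[\beta_i]-u[\alpha_i]$ for $1\le i\le6$. Then all differences $r_i-r_{i'}$ within a block lie in $\A$. Let $\B$ be the submodule generated by these differences, over all blocks. Since $P$ is $G$-invariant, $\A$ is a submodule, so $\B\subset\A$. Property (1) is clear.

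\emph{Step 3: the equation appears.} The group $\Phi$ is free, so any assignment of values in a $\Lambda$-module to its generators $\ell t$ extends to a crossed homomorphism. Restricting to $\ker\psi_\lambda$ gives a $\Lambda$-linear map on $\M$. Put $d_i=[x_i']-[x_i]$ for $i=1,2,3$. Sending the $x_i'^\mu t$ to a basis of $\Lambda^{3N}$, and the other generators to $0$, shows that the $d_i^\mu$ are a basis of a free submodule $\mathcal D\subset\M$.

By \eqref{eq:ab} and \eqref{eq:conj}, in each block $\B\cap\mathcal D$ contains
\begin{align*}
r_4-r_1&=h_3^{-1}d_3-u\,d_1,\\
r_5-r_2&=d_2-u\,h_1^{-1}d_1,\\
r_6-r_3&=h_2^{-1}d_2-u\,d_3.
\end{align*}
Eliminating $d_3$ and $d_2$, we find that the quotient of $\Lambda d_1\oplus\Lambda d_2\oplus\Lambda d_3$ by these three elements is $\Lambda/\Lambda(1-\omega)$, where
$$\omega=h_1u^{-1}h_2\,u\,h_3\,u\in\pm G.$$
So the three elements generate a submodule of dimension $2|G|+\dim\Lambda(1-\omega)$.

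Suppose that $\lambda(\mu)=3$, so that $(h_1,h_2,h_3)=(a,a^{-1},b)$. If $u\in G$, then $\omega$ is a nontrivial element of $G$ by Lemma \ref{lem:nosol}, and
$$\dim\Lambda(1-\omega)=|G|\big(1-1/\operatorname{ord}\omega\big)\ge|G|/2.$$
If $u\in-G$, then $-\omega\in G$ has odd order. As $p$ is odd, $1-\omega$ is then invertible, and the same bound holds. Summing over the blocks,
\begin{equation}\label{eq:BD}
\dim(\B\cap\mathcal D)\ge|G|\big(2N+\tfrac12|\lambda^{-1}(3)|\big).
\end{equation}

\emph{Step 4: the remaining relations.} For each block define $\pi\colon\M\to\Lambda^2$ by
$$zt\mapsto(1,0),\qquad x_3t\mapsto(0,1),\qquad x_3't\mapsto(0,1),$$
with all other generators sent to $0$. This map vanishes on $\mathcal D$, on the $r_i$ of the other blocks, and on the classes of words in $t$ and the $y_i$.

We have $g_3^{-1}tg_3=\hat b^{-1}(tztzt)\hat b$ and $[tztzt]=-2[z]$. So \eqref{eq:conj} gives $\pi[g_3^{-1}tg_3]=(-2h_3^{-1},0)$, and
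$$\pi(r_1)=(-2h_3^{-1},h_3^{-1}),\qquad\pi(r_2)=(0,0),\qquad\pi(r_3)=(0,-u).$$
Thus $\pi(r_1-r_2)$ and $\pi(r_3-r_2)$ generate $\Lambda^2$. Taking all blocks together, $\B/(\B\cap\mathcal D)$ surjects onto $\Lambda^{2N}$. Together with \eqref{eq:BD}, this proves (2).
\end{proof}

\subsection*{Climbing the tower}
Let $X$ be a surjective filling of $\Sigma$, and define $\delta$ by
$$e(X)=1+2(4N+\delta).$$
We say that a labelling \emph{extends} if its homomorphism $\pi_1(\Sigma)\to G$ factors through $\pi_1(X)$. The zero labelling extends, since $G_0$ is trivial. We write $1_S$ for the indicator function of a set $S$ of blocks.

\begin{prop}\label{prop:climb}
Suppose that $\delta\le N$ and that $\lambda$ extends. Then $\delta\ge\frac12|\lambda^{-1}(3)|$; in particular $\delta\geq 0$.

If moreover $j=\max\lambda\le2$, then there are vectors $f_\mu$, for $\mu\in\lambda^{-1}(j)$, in an $\F_{p_j}$-vector space of dimension at most $3\delta|G_j|$, with the following property: if $S\subset\lambda^{-1}(j)$ and $\sum_{\mu\in S}f_\mu=0$, then $\lambda+1_S$ extends.
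\end{prop}

\begin{proof}
The $G$-cover $X^\lambda$ of $X$ is a surjective filling of $\Sigma^\lambda$, with Euler characteristic $|G|e(X)$. Let $P\subset H^1(\Sigma^\lambda;\F_p)$ be the $G$-invariant subspace of classes that extend over $X^\lambda$. By Lemma \ref{lem:count} and \eqref{eq:b1},
$$\dim P\ge|G|(k-1-4N-\delta)+1,$$
and $|\sigma(\Sigma^\lambda,\chi)|\le4|G|(k+4N+\delta)\le C_1$ for $\chi\in P$. So Proposition \ref{prop:key} applies. By \eqref{eq:M} we have $\dim\A\le|G|(4N+\delta)$, and therefore
\begin{equation}\label{eq:slack}
0\le\dim\A/\B\le|G|\big(\delta-\tfrac12|\lambda^{-1}(3)|\big).
\end{equation}
This proves the first claim.

Now let $j\le2$ and $S\subset\lambda^{-1}(j)$. The homomorphism $\psi_{\lambda+1_S}\colon\W\to V_j\rtimes\Gamma_j$ is a lift of $\psi_\lambda$, so it is given by a crossed homomorphism $\W\to V_j$. Comparing values on the meridians shows that this crossed homomorphism is the sum of those for the singletons $\{\mu\}\subset S$. Restricting to $\ker\psi_\lambda$ gives $\Lambda$-linear maps $F_S\colon\M\to V_j$ with $F_S=\sum_{\mu\in S}F_{\{\mu\}}$.

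By \eqref{eq:theta}, each $F_S$ vanishes on all the $[\alpha_i]$ and $[\beta_i]$, hence on $\B$. Let $f_\mu\in\operatorname{Hom}(\A/\B,V_j)$ be induced by $F_{\{\mu\}}$. By \eqref{eq:slack}, this space has dimension at most $3\delta|G_j|$.

Suppose that $\sum_{\mu\in S}f_\mu=0$, so that $F_S(\A)=0$. Let $\gamma$ be in the kernel of $\pi_1(\Sigma)\to\pi_1(X)$. Then $\gamma$ lies in $\pi_1(\Sigma^\lambda)$ and is killed by every class in $P$. So its image in $\M$ lies in $\A$, and $\psi_{\lambda+1_S}$ sends $\gamma$ to the identity. Since $\pi_1(\Sigma)\to\pi_1(X)$ is onto, $\lambda+1_S$ extends.
\end{proof}

\begin{lemma}\label{lem:exact}
We have $g_{TOP}(K_N)=g_*(K_N)=4N$.
\end{lemma}

\begin{proof}
Put $g=g_{TOP}(K_N)$. By Proposition \ref{prop:surface}, $g\le g_*(K_N)\le4N$. By (C), there is a subspace $P\subset H^1(\Sigma;\F_3)$ of dimension at least $k-g$ on which $|\sigma(\Sigma,\chi)|\le2k+6g+1\le C_1$. Apply Proposition \ref{prop:key} to the zero labelling, for which $\dim\M=k$. It gives $g\ge\dim\A\ge4N$.
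\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:one}]
Take $N=1$. By Lemma \ref{lem:exact}, $g_*(K_1)=4$. A ribbon surface of genus at most $4$ would give a surjective filling of $\Sigma$ with $\delta\le0$. By Proposition \ref{prop:climb} we then have $\delta=0$, so the vector $f_1$ vanishes at every stage. Starting from the zero labelling, we find in turn that the labellings $1$, $2$ and $3$ extend. The last of these gives $\delta\ge\frac12$, a contradiction.
\end{proof}

\section{Extension to large gaps and to other $3$-manifolds}\label{sec:ext}

When $\delta>0$ some blocks may fail to climb the tower. We bound their number with Olson's theorem \cite{Ols}: any family of more than $(p-1)d$ vectors in $\F_p^d$ has a nonempty subfamily with sum zero.

\begin{thm}\label{thm:fill}
Every surjective filling $X$ of the double branched cover of $K_N$ satisfies
$$e(X)>1+2(4+10^{-8})N.$$
\end{thm}

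\begin{proof}
We must show that $\delta>10^{-8}N$, and we may assume that $\delta\le N$.

Suppose that $\lambda$ extends and $j=\max\lambda\le2$. Let $S\subset\lambda^{-1}(j)$ be a maximal subset such that $\sum_{\mu\in S}f_\mu=0$, with $f_\mu$ as in Proposition \ref{prop:climb}. Then $\lambda+1_S$ extends. By Olson's theorem, $S$ omits at most $3\delta|G_j|(p_j-1)$ elements of $\lambda^{-1}(j)$.

Start from the zero labelling and apply this step for $j=0,1,2$, stopping early if $S$ is empty. We obtain a labelling that extends, in which all but at most
$$3\delta\,(1\cdot2+3\cdot12+507\cdot8190)=12457104\,\delta$$
blocks have label $3$. By Proposition \ref{prop:climb}, at most $2\delta$ blocks have label $3$. Hence $N\le12457106\,\delta$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:many}]
The values of $g_{TOP}$ and $g_*$ are given by Lemma \ref{lem:exact}. The bound on $g_{hr}$ follows by applying Theorem \ref{thm:fill} to the double cover of $\D^4$ branched along a homotopy-ribbon surface.
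\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:Y}]
Proposition \ref{prop:surface} gives a smooth cobordism of genus $4N$ from the unknot to $K_N$ in $S^3\times[0,1]$. Summing it with $K\times[0,1]$ along an arc, as in \cite[Sec.~1]{Cel}, gives the required surface.

Now let $F$ be a ribbon cobordism of genus $g$ from $K$ to $K\#K_N$. Its class in $H_2(Y\times[0,1],\partial;\Z/2)\cong H_1(Y;\Z/2)$ is $[K]=0$. So there is a double cover $X_0$ of $Y\times[0,1]$ branched along $F$, and $e(X_0)=2g$. Its lower boundary is $Z_0$ and its upper boundary is $Z_1\#\Sigma$, where $Z_0$ and $Z_1$ are double covers of $Y$ branched along $K$. Since $F$ is ribbon, $\pi_1(Z_1\#\Sigma)\to\pi_1(X_0)$ is onto.

There are finitely many double covers of $Y$ branched along $K$. Fix a simply connected $4$-manifold bounded by each of them. Attach a $3$-handle to $X_0$ along the connected sum sphere, and cap off $Z_0$ and $Z_1$ with the chosen manifolds. The result $X$ is a surjective filling of $\Sigma$, and $e(X)\le1+2g+2C$ for a constant $C$ depending only on $(Y,K)$. Theorem \ref{thm:fill} finishes the proof.
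\end{proof}

\begin{rmk}
Taking $K$ to be the unknot, we see that every $Y$ contains knots whose cobordism genus $\widetilde g_*$, in the sense of \cite{Cel}, is not realized by a ribbon cobordism from the unknot. Some hypothesis on $K$ is needed in Theorem \ref{thm:Y}. Indeed, if $K=S^1\times\{pt\}\subset S^1\times S^2$, then $K\#K_N$ is isotopic to $K$ by the light bulb trick.
\end{rmk}

\section{Final remarks}

The slice-ribbon conjecture says that the vanishing of $g_r$ depends only on the concordance class. The value of $g_r$ does not have this property.

\begin{cor}
The ribbon genus is not a smooth concordance invariant. Its values on two concordant knots can differ by an arbitrarily large amount.
\end{cor}

\begin{proof}
Take a smooth surface of genus $4N$ for $K_N$. Rearrange its critical points so that, moving inwards from $S^3$, we first meet the local maxima, and next a set of saddles fusing the new circles to the knot. The cross-section just after these saddles is a knot $K_N'$ concordant to $K_N$, and the rest of the surface is ribbon. Hence $g_r(K_N')\le4N$, and we conclude by Theorem \ref{thm:many}.
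\end{proof}

For links, planar surfaces already suffice.

\begin{cor}
There is an oriented link $L\subset S^3$ which bounds a smooth surface in $\D^4$ consisting of disks and two pairs of pants, but bounds no oriented ribbon surface with the same or larger Euler characteristic.
\end{cor}

\begin{proof}
Take the link $L$ from the proof of Proposition \ref{prop:surface}, with $N=1$. The components of $U$ bound disks. Each of the annuli $c\times I$ and $c\times I'$ contributes two disks joined by three bands, with three boundary circles, which is a pair of pants. A ribbon surface for $L$ with at least the same Euler characteristic, together with the $k$ bands, would give $g_r(K_1)\le4$.
\end{proof}

\begin{rmk}
It is instructive to see why the obstruction does not apply to the surface of Proposition \ref{prop:surface}. For a general filling, the characters of order $p$ provided by duality extend only with values in some $\Z/p^r$. The equation of Lemma \ref{lem:nosol} becomes solvable after this enlargement. Indeed, replace $\F_{p_2}$ by $\Z/p_2^2$, the number $2$ in the action of $V_1$ by its lift $\xi$ of order $13$, and $b$ by $p_2b$. Since $2-\xi$ is $p_2$ times a unit, the equation $(2-a)s+p_2b=0$ has a solution. It is surjectivity on $\pi_1$ that rules out such an enlargement.
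\end{rmk}

We have made no attempt to keep the knots small, or to optimize the constant $10^{-8}$.

\begin{ques}
What is the least slice genus of a knot with $g_r>g_*$? Is the ratio $g_r/g_*$ bounded on knots that are not slice?
\end{ques}

By Theorem \ref{thm:one} the answer to the first question is at most $4$. The slice-ribbon conjecture asserts that it is not $0$.

\end{document}
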